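\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathcal M}
\newcommand{\R}{\mathbb R}
\newcommand{\cR}{\overline{\mathcal R}}
\newcommand{\K}{\mathfrak K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title[The Closing Lemma in Infinite Dimension]{The Closing Lemma for Infinite Dimensional Dynamical Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $C^1$ closing lemma of Pugh and the ergodic closing lemma of Ma\~n\'e for dissipative maps of Banach spaces, with no inertial manifold and no hyperbolicity. More precisely, let $f$ be a $C^1$ map which is injective and has compact derivative on its attractor. Then every non-wandering point is approximated by periodic points of arbitrarily $C^1$-small finite rank perturbations of $f$, and almost every orbit, for any invariant measure, is shadowed by such periodic orbits. For noncompact derivatives the size of the perturbation is controlled by their measure of noncompactness. In finite dimension we remove the injectivity and obtain the closing lemma for every $C^1$ self-map of a closed manifold, whatever its critical set. As an application, we prove the general density theorem for compact maps of separable Banach spaces.
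\end{abstract}

\maketitle

\section{Introduction and statement of the results}

The long time behavior of a dissipative evolution equation is described by its global attractor, a compact invariant subset of an infinite dimensional phase space. A long-standing program is to develop on this set the qualitative theory that is available for diffeomorphisms of compact manifolds \cite{HMO,Henry}. When there is an inertial manifold, one can try to import the finite dimensional theorems. The constructions of these manifolds need spectral conditions that many equations do not satisfy, so one looks for results that are independent of such a reduction.

A central theme of the program is the relation between pseudo orbits and true orbits. Arrieta, Carvalho and Takaessu \cite{ACT} considered Morse--Smale semigroups in Hilbert spaces whose non-wandering set is a finite set of equilibria. They obtained Lipschitz shadowing on the attractor and H\"older shadowing around it. These systems have no nontrivial recurrence. The infinite dimensional theorems that produce periodic orbits out of recurrent ones rely on some form of hyperbolicity, which may be uniform \cite{CLP}, nonuniform \cite{LY} or generalized \cite{Tik}. An irrational rotation shows that some hypothesis is needed if the system is kept fixed. Results of Kupka--Smale type, such as \cite{BJR}, describe equilibria, periodic orbits and their connections, but say little about the rest of the recurrence; see the discussion in \cite[Section 5]{JR}.

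In finite dimension, the tool that applies to every diffeomorphism is Pugh's closing lemma \cite{Pugh1,Pugh2,PR,Mai}: a non-wandering point becomes periodic after an arbitrarily $C^1$-small perturbation. Ma\~n\'e \cite{Mane2} showed that, for almost every point, the new periodic orbit can be chosen to shadow the old orbit during its whole period. These two theorems are the basis of $C^1$-generic dynamics and of the solution of the stability conjecture. For noninvertible maps of compact manifolds the closing lemma was proved by Wen when there are no critical points \cite{Wen1} or finitely many \cite{Wen2}, and by Rovella and Sambarino for a residual set of maps \cite{RS}. To our knowledge it has remained open for general noninvertible maps, and no version was available in infinite dimension.

We are thus led to ask whether recurrence on a global attractor can always be turned into periodicity by a small perturbation. Our main result gives a positive answer. Let $X$ be a real Banach space, let $\U\subset X$ be open and let $f:\U\to\U$ be a $C^1$ map with attractor $\A$ (Definition \ref{def:att}). Put
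\[
\kappa=\max_{x\in\A}\beta(Df(x)),
\]
where $\beta$ is the measure of noncompactness (Definition \ref{def:beta}). Thus $\kappa=0$ exactly when $Df(x)$ is compact for all $x\in\A$. An \textbf{$\eta$-perturbation} is a smooth map $h:X\to X$, with values in a finite dimensional subspace, such that
\[
\sup_X|h|<\eta\qquad\text{and}\qquad \sup_X\|Dh\|<20\kappa+\eta .
\]

\begin{theorem}\label{thm:main}
Assume that
\begin{enumerate}
\item[(H1)] $f|_{\A}$ is injective;
\item[(H2)] $\kappa<1$.
\end{enumerate}
Then:
\begin{enumerate}
\item For every non-wandering point $x$ and every $\eta>0$ there is an $\eta$-perturbation $h$ such that $f+h$ has a periodic point $y$ with $|y-x|<\eta$.
\item Let $\mu$ be an invariant Borel probability measure on $\A$. For $\mu$-almost every $x$ and every $\eta>0$ there are an $\eta$-perturbation $h$, a point $y$ and $n\ge1$ such that $(f+h)^n(y)=y$ and
\[
|f^k(x)-(f+h)^k(y)|<\eta,\qquad 0\le k\le n .
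\]
\end{enumerate}
In particular, if $Df$ is compact on $\A$, the perturbations are arbitrarily small in the $C^1$ norm.
\end{theorem}

Hypothesis (H1) is backward uniqueness on the attractor, and is part of the definition of Morse--Smale semigroup in \cite{ACT}. The derivative need not be injective or have closed range, and $X$ need not admit smooth bump functions. The theorem applies with $\kappa=0$ to reaction--diffusion equations and to the two dimensional Navier--Stokes equations (Example \ref{ex:pde}). In finite dimension we can also dispense with (H1).

\begin{theorem}\label{thm:endo}
Let $\M$ be a closed manifold, let $f:\M\to\M$ be any $C^1$ map and let $x$ be a non-wandering point of $f$. Then every $C^1$ neighborhood of $f$ contains a map for which $x$ is periodic.
\end{theorem}

Let us describe the proof of Theorem \ref{thm:main}. As in Pugh's argument, we select two close points of an orbit and move from one to the other in $N$ small jumps. Each jump has to be much shorter than the distance to the rest of the orbit. The classical way of achieving this uses two facts:
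\begin{enumerate}
\item[(P1)] products of invertible $d\times d$ matrices can be sorted, along a subsequence, into finitely many directions of growth, which are then treated one at a time;
\item[(P2)] the region free of other orbit points can be transported by the inverse of the derivative.
\end{enumerate}
Neither is available for compact operators. We measure the distance between two returns by the least energy of a sequence of jumps joining them, the $k$-th jump being given a weight $\rho_k$. This defines an equivalent norm on $X$, and what we need is that no single step be dominant for this norm. If every choice of weights had a dominant step, the Knaster--Kuratowski--Mazurkiewicz lemma would give weights for which \emph{all} steps are dominant. For large $N$ this contradicts the contraction of high dimensional volumes. This argument replaces (P1). The weights play a role similar to those of Lewis \cite{Lewis} in the geometry of normed spaces. To replace (P2), we push every obstacle forward to the last step, so that no inverse is ever used. Item (2) follows Ma\~n\'e's idea of counting the points that can be closed, with the finite fractal dimension of $\A$ in place of the Lebesgue density theorem.

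As an application we obtain the general density theorem in infinite dimension (Theorem \ref{thm:generic}). For a generic compact map, hyperbolic periodic points are dense in the non-wandering set and every ergodic measure is a limit of periodic ones. So, generically, either there are infinitely many hyperbolic periodic orbits, or the non-wandering set is finite and hyperbolic, as in the Morse--Smale condition.

We point out two limitations. When $f$ is the time-$t$ map of an equation, we perturb $f$ as a map, and we do not claim that $f+h$ comes from an equation of the same form. Also, when $\kappa>0$, as for the damped wave equation, we obtain the bound $20\kappa+\eta$ on $Dh$ and not an arbitrarily small one.

The paper is organized as follows. Section \ref{sec:basic} collects definitions and known facts. Items (1) and (2) of Theorem \ref{thm:main} are proved in Sections \ref{sec:closing} and \ref{sec:ergodic}, and Theorem \ref{thm:endo} in Section \ref{sec:endo}. Section \ref{sec:appl} contains the applications. Two auxiliary lemmas are proved in the Appendix.

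\section{Basic concepts and known facts}\label{sec:basic}

We denote by $|\cdot|$ the norms of $X$ and of its dual, and by $B_X$ the closed unit ball of $X$.

\begin{definition}\label{def:att}
A compact set $\A\subset\U$ is the \textbf{attractor} of $f:\U\to\U$ if $f(\A)=\A$ and $\sup_{u\in\U}\dist(f^n(u),\A)\to0$ as $n\to\infty$.
\end{definition}

If a semigroup $\{\mathcal T(t):t\ge0\}\subset C^1(X)$ has a global attractor $\A$, this holds for $f=\mathcal T(t)$, $t>0$, on any bounded open neighborhood of $\A$ that $f$ maps into itself. Such neighborhoods exist: take the points whose forward orbit under $f$ stays in a given open ball containing $\A$.

\begin{definition}
An \textbf{orbit segment} of length $n\ge1$ is a sequence $x_0,\dots,x_n$ with $x_{k+1}=f(x_k)$. A point $x$ is \textbf{non-wandering} if every neighborhood of $x$ contains both endpoints of some orbit segment. The set of these points is denoted by $\Omega(f)$.
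\end{definition}

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If $b$ is not periodic and both endpoints of an orbit segment tend to $b$, then its length tends to infinity.
\item $\Omega(f)\subset\A$, and orbits that start close enough to $\A$ stay within any prescribed distance of $\A$.
\item Assume (H1). Let $b_0,\dots,b_N$ be an orbit segment in $\A$. If $q_0,\dots,q_N$ is an orbit segment with $\dist(q_0,\A)\to0$ and $q_N\to b_N$, then $q_k\to b_k$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from the continuity of the iterates of $f$. Item (2) follows from (1), the attraction property and the compactness of $\A$. In (3), every subsequence of the points $q_0$ has a limit point in $\A$, which $f^N$ maps to $b_N$. By (H1) this point is $b_0$.
\end{proof}

\begin{definition}\label{def:beta}
For $L\in\mathcal L(X)$, the \textbf{measure of noncompactness} $\beta(L)$ is the infimum of the numbers $r$ such that $L(B_X)$ can be covered by finitely many balls of radius $r$.
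\end{definition}

Note that $|\beta(L)-\beta(L')|\le\|L-L'\|$, and that $\beta(L+K)\le\|L\|$ if $K$ is compact. The next lemma goes back to Mallet-Paret \cite{MP} and Ma\~n\'e \cite{Mane1}. Its proof is recalled in the Appendix.

\begin{lemma}\label{lem:cover}
\begin{enumerate}
\item Let $\mathcal F\subset\mathcal L(X)$ be compact and $\delta>\max_{\mathcal F}\beta$. There is $\nu\in\mathbb N$ such that, for all $m$ and all $L_1,\dots,L_m\in\mathcal F$, the set $L_m\cdots L_1(B_X)$ is covered by $\nu^m$ balls of radius $\delta^m$.
\item If $\kappa<1$, there are $C,d>0$ such that $\A$ is covered by at most $Cr^{-d}$ balls of radius $r$, for all $r\in(0,1]$.
\end{enumerate}
\end{lemma}

We now single out the periodic pseudo orbits that can be made into true orbits.

\begin{definition}
A \textbf{$\theta$-cycle} of $f$ is a list $(z_1,\dots,z_n)$ of $n\ge2$ distinct points of $\U$ such that, with $z_{n+1}=z_1$,
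\[
|z_{j+1}-f(z_j)|\le\theta\min_{1\le i\le n,\ i\ne j}|z_i-z_j|,\qquad 1\le j\le n .
\]
The vector $z_{j+1}-f(z_j)$ is the \textbf{jump} at $z_j$.
\end{definition}

\begin{lemma}\label{lem:realize}
Every $\theta$-cycle of $f$ is a periodic orbit of $f+h$ for some smooth $h:X\to X$ with values in a finite dimensional subspace, such that $\|Dh\|\le3\theta$ and $|h|$ is bounded by the norm of the largest jump.
\end{lemma}

This is also proved in the Appendix. We will use two classical results.

\begin{theorem}[Knaster--Kuratowski--Mazurkiewicz \cite{KKM}]\label{thm:kkm}
Let $F_1,\dots,F_N$ be closed subsets of $\Delta=\{\tau\in[0,1]^N:\sum\tau_k=1\}$. If every $\tau\in\Delta$ belongs to some $F_k$ with $\tau_k>0$, then $F_1\cap\dots\cap F_N\neq\emptyset$.
\end{theorem}

\begin{theorem}[Tur\'an, see \cite{AS}]\label{thm:turan}
A graph with $W$ vertices and at most $WD$ edges has a set of at least $W/(2D+1)$ pairwise non-adjacent vertices.
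\end{theorem}

\begin{example}\label{ex:pde}
Consider a dissipative reaction--diffusion equation with smooth nonlinearity, or the two dimensional Navier--Stokes equations with time independent force, in a smooth bounded domain. In the usual phase spaces, $\mathcal T(t)$ is a compact $C^1$ map for $t>0$, and it is injective by backward uniqueness \cite{Henry,Temam}. The derivative of a compact map is compact, so (H1) holds and $\kappa=0$.

For the subcritical damped wave equation considered in \cite{ACT}, $\mathcal T(t)$ is invertible and $D\mathcal T(t)$ is a compact perturbation of the linear damped wave semigroup. Hence (H1) holds and $\kappa\le Ce^{-at}$ for some $C,a>0$. The perturbation of $\mathcal T(t)$ in Theorem \ref{thm:main} is then exponentially small in $t$.
\end{example}

\section{The Closing Lemma near the Attractor}\label{sec:closing}

In this section we prove item (1) of Theorem \ref{thm:main}. Subsection \ref{sub:norm} is purely linear and contains the main new step. In Subsection \ref{sub:iso} we select the return to be closed, and in Subsection \ref{sub:close} we close it.

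\subsection{An adapted norm}\label{sub:norm}

Given $L_1,\dots,L_N\in\mathcal L(X)$, put
\[
A_k=L_N\cdots L_{k+1}\quad(0\le k<N),\qquad A_N=I .
\]
Given weights $\rho_1,\dots,\rho_N\ge0$ with $\rho_N>0$, define
\begin{equation}\label{eq:norm}
\|v\|_\rho=\inf\Big\{\Big(\sum_{k=1}^N|\theta_k|^2\Big)^{1/2}:\ \theta_k\in X,\ v=\sum_{k=1}^N\rho_kA_k\theta_k\Big\}.
\end{equation}
This is the quotient norm induced by a bounded linear map of $X^N$ onto $X$. Hence it is equivalent to $|\cdot|$, and its dual norm is
\begin{equation}\label{eq:dual}
\|\xi\|_\rho^*=\Big(\sum_{k=1}^N\rho_k^2\,|A_k^*\xi|^2\Big)^{1/2}.
\end{equation}

\begin{proposition}\label{prop:weights}
Let $\mathcal F\subset\mathcal L(X)$ be compact and let $\eps>\max_{\mathcal F}\beta$. There is $N\in\mathbb N$ such that for all $L_1,\dots,L_N\in\mathcal F$ there are positive weights with
\begin{equation}\label{eq:good}
\rho_k\|A_{k-1}u\|_\rho\le\eps|u|,\qquad u\in X,\quad 1\le k\le N .
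\end{equation}
\end{proposition}

\begin{proof}
Fix $\delta$ and $\gamma$ with $\max_{\mathcal F}\beta<\delta<\gamma<\eps$. Let $\nu$ be given by Lemma \ref{lem:cover}(1), and let $M$ bound the norms of the operators in $\mathcal F$. Choose integers $n,D,W$ with
\[
\nu(\delta/\gamma)^n<1,\qquad D\ge(2nM/\gamma)^2,\qquad W=n(2D+1).
\]
Let $N=W+m$, with $m$ large, to be fixed at the end.

\emph{Step 1: a covering of the simplex.} To $\tau\in\Delta$ we associate the weights
\[
\rho_0=0,\qquad\rho_k=\gamma\rho_{k-1}+\tau_k\quad(1\le k\le N).
\]
Then $\rho_N>0$ and $\rho_l\le\gamma^{l-N}\rho_N$ for all $l$. Put
\[
c_k(\tau)=\sup_{|u|\le1}\|A_ku\|_\rho=\sup_{\xi\ne0}\frac{|A_k^*\xi|}{\|\xi\|_\rho^*},\qquad 0\le k<N.
\]
By \eqref{eq:dual} we have $\rho_kc_k\le1$. Since $\|\xi\|^*_\rho\ge\rho_N|\xi|$ and $\rho_N$ is bounded below on $\Delta$, the functions $c_k$ are continuous. So the sets
\[
F_k=\{\tau\in\Delta:\rho_kc_{k-1}\ge\eps\},\qquad 1\le k\le N,
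\]
are closed. If $\tau_k=0$, then $\rho_kc_{k-1}=\gamma\rho_{k-1}c_{k-1}\le\gamma<\eps$, and so $\tau\notin F_k$.

If the sets $F_k$ do not cover $\Delta$, their complement is relatively open and contains a point with all $\tau_k>0$. The corresponding weights are positive and satisfy \eqref{eq:good}. Assume then that they cover $\Delta$. By Theorem \ref{thm:kkm} there is $\tau\in F_1\cap\dots\cap F_N$. We fix this $\tau$ and derive a contradiction.

\emph{Step 2: an almost diagonal matrix.} For each $k$ there are $u_k\in B_X$ and $\xi_k\in X^*$ with $\|\xi_k\|_\rho^*=1$ and $\rho_k\langle\xi_k,A_{k-1}u_k\rangle\ge\gamma$. Put
\[
a_{kl}=\rho_l\langle\xi_k,A_{l-1}u_l\rangle .
\]
Since $A_{l-1}=A_lL_l$, we have $|a_{kl}|\le M\rho_l|A_l^*\xi_k|$. Thus
\[
a_{kk}\ge\gamma,\qquad\sum_{l=1}^Na_{kl}^2\le M^2 ,
\]
and each row has at most $D$ entries of modulus greater than $\gamma/(2n)$. Join two distinct indices $k,l\in\{1,\dots,W\}$ when $|a_{kl}|$ or $|a_{lk}|$ exceeds $\gamma/(2n)$. This graph has at most $WD$ edges. By Theorem \ref{thm:turan} there is a set $I\subset\{1,\dots,W\}$ with $n$ elements such that $|a_{kl}|\le\gamma/(2n)$ for all distinct $k,l\in I$.

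Define $J:\R^I\to X$ by
\[
Jt=\rho_N^{-1}\sum_{l\in I}t_l\,\rho_lA_{l-1}u_l .
\]
Given $t$, take $k\in I$ with $|t_k|=|t|_\infty$. Since $\rho_N|\xi_k|\le1$,
\begin{equation}\label{eq:lower}
|Jt|\ge\rho_N|\langle\xi_k,Jt\rangle|=\Big|\sum_{l\in I}a_{kl}t_l\Big|\ge\frac\gamma2\,|t|_\infty .
\end{equation}

\emph{Step 3: comparison of volumes.} For $l\le W$ we have $A_{l-1}=A_WL_W\cdots L_l$ and $\rho_l/\rho_N\le\gamma^{-m}\gamma^{l-W}$. Therefore
\[
J([-1,1]^I)\subset C\gamma^{-m}A_W(B_X),\qquad C=\sum_{l=1}^W\gamma^{l-W}M^{W-l+1}.
\]
The operator $A_W$ is a product of $m$ elements of $\mathcal F$. By Lemma \ref{lem:cover}(1), the set $J([-1,1]^I)$ is covered by $\nu^m$ balls of radius $C(\delta/\gamma)^m$. By \eqref{eq:lower}, the cube $[-1,1]^I$ is then covered by $\nu^m$ sets of diameter at most $4C\gamma^{-1}(\delta/\gamma)^m$ in the norm $|\cdot|_\infty$. Comparing Lebesgue measures,
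\[
2^n\le(4C/\gamma)^n\big(\nu(\delta/\gamma)^n\big)^m .
\]
This is false for large $m$, and how large depends only on $\mathcal F$ and $\eps$.
\end{proof}

\subsection{Isolated returns}\label{sub:iso}

Let $\|\cdot\|$ be a norm on $X$. The following selection is a form of the one introduced by Pugh \cite{Pugh1}.

\begin{definition}
The \textbf{gap} of an orbit segment $x_0,\dots,x_n$ is $s=\|x_n-x_0\|$. The segment is \textbf{isolated} if its points are distinct and
\[
\min\{\|x_l-x_0\|,\|x_l-x_n\|\}\ge0.9\,s,\qquad 0<l<n .
\]
\end{definition}

\begin{lemma}\label{lem:iso}
An orbit segment $x_0,\dots,x_n$ of distinct points with gap $s$ contains an isolated segment $x_i,\dots,x_j$ with gap at most $s$, whose endpoints are within distance $9s$ of $\{x_0,x_n\}$.
\end{lemma}

\begin{proof}
If the segment is not isolated, replace one endpoint by an intermediate point, so that the gap is multiplied by a factor less than $0.9$. Repeat this as long as possible. The process stops because the length decreases. The endpoint introduced at the $a$-th step is within $0.9^as$ of an endpoint of the previous segment, and $\sum_{a\ge1}0.9^a=9$.
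\end{proof}

\subsection{Closing an isolated return}\label{sub:close}

\begin{proposition}\label{prop:close}
Assume (H1). Let $b\in\A$ be non-periodic and let $\eps>\kappa$. There are an equivalent norm $\|\cdot\|$ on $X$ and constants $\sigma,C>0$ with the following property. Let $x_0,\dots,x_n$ be an isolated orbit segment with gap $s$, such that
\[
\|x_0-b\|<\sigma,\qquad\|x_n-b\|<\sigma,\qquad\max_l\dist(x_l,\A)<\sigma .
\]
Then there is a smooth $h:X\to X$, with values in a finite dimensional subspace, such that $|h|\le Cs$, $\|Dh\|\le20\eps$, and $g=f+h$ satisfies
\[
g^n(x_0)=x_0,\qquad|g^l(x_0)-x_l|\le Cs\quad(0\le l\le n).
\]
\end{proposition}

\begin{proof}
Let $N$ be given by Proposition \ref{prop:weights} for $\mathcal F=\{Df(x):x\in\A\}$. Let $b_0,\dots,b_N=b$ be the orbit segment in $\A$ that ends at $b$. Its points are distinct because $b$ is not periodic. Put $L_k=Df(b_{k-1})$, choose positive weights satisfying \eqref{eq:good}, and let $\|\cdot\|=\|\cdot\|_\rho$. These data are now fixed. We write $o(s)$ for a quantity whose quotient by $s$ tends to zero as $\sigma\to0$, uniformly over the segments in the statement.

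By Lemma \ref{lem:basic}, $n>N$ for small $\sigma$, and the points
\[
q_k=x_{n-N+k},\qquad 0\le k\le N,
\]
tend to $b_k$ as $\sigma\to0$. Since $f$ is $C^1$, for each fixed constant $C_1$ we have
\begin{equation}\label{eq:lin}
f^{l-k}(q_k+u)=q_l+L_l\cdots L_{k+1}u+o(s),\qquad|u|\le C_1s,\quad 0\le k<l\le N .
\end{equation}

\emph{Step 1: the pseudo orbit.} By \eqref{eq:norm} we can write
\[
x_0-x_n=\sum_{k=1}^N\rho_kA_k\theta_k,\qquad\sum_{k=1}^N|\theta_k|^2\le(1.01\,s)^2 .
\]
Define
\[
d_0=0,\qquad d_k=L_kd_{k-1}+\rho_k\theta_k,\qquad y_k=q_k+d_k,\qquad w_k=A_kd_k .
\]
Then $|d_k|=O(s)$ and $w_k=\sum_{a\le k}\rho_aA_a\theta_a$. In particular $d_N=w_N=x_0-x_n$, so that $y_0=x_{n-N}$ and $y_N=x_0$. Consider the list of $n$ points
\[
\Gamma=(x_0,\dots,x_{n-N-1},y_0,\dots,y_{N-1}).
\]
Its only nonzero jumps are at the points $y_{k-1}$, $1\le k\le N$. By \eqref{eq:lin}, $y_k-f(y_{k-1})=\rho_k\theta_k+o(s)$. Since $\rho_k>0$, for small $\sigma$ we get
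\begin{equation}\label{eq:jump}
|y_k-f(y_{k-1})|\le1.02\,\rho_ks .
\end{equation}

\emph{Step 2: separation.} We claim that, for small $\sigma$, every entry $z$ of $\Gamma$ other than the entry $y_{k-1}$ satisfies
\begin{equation}\label{eq:sep}
|z-y_{k-1}|\ge\frac{\rho_ks}{6\eps}.
\end{equation}
If $z=y_a$ with $a\neq k-1$, this holds because $b_a\ne b_{k-1}$ and $s\le2\sigma$. Suppose that it fails for $z=x_l$ with $0\le l\le n-N-1$. Put $u=x_l-y_{k-1}$ and $l'=l+N-k+1$, so that $0<l'<n$. Since $x_l=q_{k-1}+d_{k-1}+u$, formula \eqref{eq:lin} gives
\[
x_{l'}-x_n=w_{k-1}+A_{k-1}u+o(s),\qquad
x_{l'}-x_0=(w_{k-1}-w_N)+A_{k-1}u+o(s).
\]
By \eqref{eq:good}, $\|A_{k-1}u\|\le s/6$. By \eqref{eq:norm},
\[
\|w_{k-1}\|^2+\|w_N-w_{k-1}\|^2\le\sum_{a<k}|\theta_a|^2+\sum_{a\ge k}|\theta_a|^2\le(1.01\,s)^2 ,
\]
so one of these two norms is at most $0.72\,s$. Consequently
\[
\min\{\|x_{l'}-x_n\|,\|x_{l'}-x_0\|\}\le0.72\,s+\frac s6+o(s)<0.9\,s .
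\]
This contradicts the isolation of the segment and proves \eqref{eq:sep}.

By \eqref{eq:jump} and \eqref{eq:sep}, $\Gamma$ is a $\theta$-cycle with $\theta=6.12\,\eps$. Lemma \ref{lem:realize} makes it a periodic orbit of $f+h$, with $|h|=O(s)$ and $\|Dh\|\le20\eps$. For $0\le l\le n$, the difference $g^l(x_0)-x_l$ is either zero or one of the vectors $d_k$, so it is $O(s)$.
\end{proof}

\begin{proof}[Proof of item (1) of Theorem \ref{thm:main}]
We may assume that $x$ is not periodic. Choose $\eps>\kappa$ with $20\eps<20\kappa+\eta$, and apply Proposition \ref{prop:close} with $b=x$. There are orbit segments with both endpoints arbitrarily close to $x$. By Lemma \ref{lem:basic}(2) they lie arbitrarily close to $\A$. If two points of such a segment coincide, then its last point is periodic, and we take $h=0$. Otherwise Lemma \ref{lem:iso} gives an isolated segment with endpoints as close to $x$ as we wish, and Proposition \ref{prop:close} closes it.
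\end{proof}

Hypothesis (H2) has not been used so far.

\section{Shadowing of Typical Orbits}\label{sec:ergodic}

In this section we prove item (2) of Theorem \ref{thm:main}. Fix $\eta>0$ and $\eps>\kappa$ with $20\eps<20\kappa+\eta$. Let $G_\eta$ be the set of points $x\in\A$ for which $h$, $y$ and $n$ as in item (2) exist. This set is open in $\A$, and it suffices to prove that $\mu(G_\eta)=1$ for each $\eta$.

By the ergodic decomposition we may assume that $\mu$ is ergodic. Periodic points belong to $G_\eta$, so we may also assume that they form a null set. Fix a non-periodic point $b$ in the support of $\mu$, and let $\|\cdot\|$, $\sigma$ and $C$ be given by Proposition \ref{prop:close}. In this section $B(x,r)$ is the open ball for the norm $\|\cdot\|$.

Let $Z_r$ be the Borel set of the points of $\A$ that start an isolated orbit segment with gap at most $r$ and both endpoints in $B(b,\sigma)$. The sets $Z_r$ decrease as $r$ decreases.

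\begin{lemma}\label{lem:count}
$\inf_{r>0}\mu(Z_r)>0$.
\end{lemma}

\begin{proof}
We first find scales at which $\mu$ is doubling on a large set. Put
\[
I(r)=-\int\log\mu(B(x,r))\,d\mu(x).
\]
By (H2) and Lemma \ref{lem:cover}(2), for $r\le1$ the set $\A$ has a Borel partition into at most $C'r^{-d}$ sets of diameter less than $r$. The ball $B(x,r)$ contains the atom of $x$. So $I(r)$ is at most the entropy of the partition, and $I(r)\le d\log(1/r)+\log C'$. It follows that, for infinitely many $r$ of the form $40^{-k}$,
\[
\int\log\frac{\mu(B(x,40r))}{\mu(B(x,r))}\,d\mu(x)=I(r)-I(40r)\le D:=(d+1)\log40 .
\]
Fix such an $r$ with $20r<\sigma/2$. Let $a=\mu(B(b,\sigma/2))>0$ and $\Lambda=e^{2D/a}$. The integrand above is nonnegative. By Markov's inequality there is $G\subset\A\cap B(b,\sigma/2)$ with $\mu(G)\ge a/2$ such that
\[
\mu(B(x,40r))\le\Lambda\,\mu(B(x,r)),\qquad x\in G .
\]
Let $\{c_1,\dots,c_m\}$ be a maximal subset of $G$ with mutual distances at least $40r$. The balls $B(c_t,40r)$ cover $G$, and hence
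\begin{equation}\label{eq:mass}
\sum_{t=1}^m\mu(B(c_t,r))\ge\frac{a}{2\Lambda}.
\end{equation}
The balls $B(c_t,20r)$ are pairwise disjoint and contained in $B(b,\sigma)$.

Now take a non-periodic point $x\in\A$. By (H1), the points of its orbit are distinct. Let $i'<j'$ be consecutive times at which this orbit visits $B(c_t,r)$. By Lemma \ref{lem:iso} there is $i\in[i',j')$ with
\[
f^i(x)\in Z_{2r}\cap B(c_t,20r).
\]
For fixed $t$ the intervals $[i',j')$ are disjoint. Birkhoff's ergodic theorem therefore gives
\[
\mu(Z_{2r}\cap B(c_t,20r))\ge\mu(B(c_t,r)).
\]
Summing over $t$ and using \eqref{eq:mass}, we get $\mu(Z_{2r})\ge a/(2\Lambda)$. This bound holds for arbitrarily small $r$ and does not depend on $r$.
\end{proof}

\begin{proof}[Proof of item (2) of Theorem \ref{thm:main}]
By Lemma \ref{lem:count}, the set $Z$ of non-periodic points of $\bigcap_{r>0}Z_r$ has positive measure. By ergodicity, almost every $x$ can be written as $x=f^m(p)$ with $p\in Z$ and $m\ge0$. Fix such $x$, $p$ and $m$.

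There are isolated segments $p,\dots,f^n(p)$, with endpoints in $B(b,\sigma)$, whose gaps $s$ tend to zero. Their lengths tend to infinity, so we may assume $n\ge m$. Proposition \ref{prop:close} gives $g=f+h$ with $g^n(p)=p$ and
\[
|g^l(p)-f^l(p)|\le Cs,\qquad 0\le l\le n .
\]
For $0\le l\le m$ we also have
\[
|g^{n+l}(p)-f^{n+l}(p)|\le Cs+|f^l(p)-f^l(f^n(p))| .
\]
The right-hand side tends to zero with $s$, because $m$ is fixed. Thus, for small $s$, the map $h$ is an $\eta$-perturbation and $y=g^m(p)$ satisfies the conclusion of item (2). Hence $x\in G_\eta$.
\end{proof}

\section{Maps that are not Injective}\label{sec:endo}

In this section we prove Theorem \ref{thm:endo}. Without injectivity, different returns to a neighborhood of $x$ may have different pasts, so the norm of Subsection \ref{sub:norm} cannot be chosen in advance. Following an idea of Wen \cite{Wen1}, we first select the later return and only afterwards, knowing its past, the earlier one. The presence of critical points is handled, as in Section \ref{sec:closing}, by pushing all obstacles forward.

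We begin with the linear problem. Let $E=E_0,E_1,E_2,\dots$ be finite dimensional Euclidean spaces, and let $L_k:E_k\to E_{k-1}$, $k\ge1$, be linear maps of norm at most $M$, where $M\geq1$. In this section the index counts backward time:
\[
A_0=I,\qquad A_k=L_1\cdots L_k:E_k\to E .
\]
Let $K_k\subset E$ be the image under $A_k$ of the closed unit ball of $E_k$. Fix $\eps>0$ and a nonempty closed discrete set $S\subset E$ with $0\notin S$.

\begin{definition}
An \textbf{admissible move at step $k\ge0$} takes $w\in E$ to a point $w+A_k\theta\notin S$, where $\theta\in E_k$ and, for some $r>0$,
\begin{equation}\label{eq:move}
|\theta|\le\eps r,\qquad(w+rK_{k+1})\cap S=\emptyset .
\end{equation}
We denote by $\mathcal R_k$ the set of points that can be reached from $0$ by admissible moves at steps $N-1,N-2,\dots,k$, in this order, for some $N\ge k$.
\end{definition}

\begin{lemma}\label{lem:game}
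$\dist(\mathcal R_0,S)=0$.
\end{lemma}

\begin{proof}
The move with $\theta=0$ is admissible at every point outside $S$. Hence $0\in\mathcal R_{k+1}\subset\mathcal R_k$. Let $\cR_k$ be the closure of $\mathcal R_k$. We first note that
\begin{equation}\label{eq:closure}
w\in\cR_{k+1}\ \text{ and \eqref{eq:move} }\ \Longrightarrow\ w+A_k\theta\in\cR_k .
\end{equation}
Indeed, \eqref{eq:move} also holds for all $w'\in\mathcal R_{k+1}$ near $w$. Since $S$ is discrete and $w'\notin S$, there are $t<1$ arbitrarily close to $1$ with $w'+tA_k\theta\notin S$, and these points belong to $\mathcal R_k$.

Suppose that $\delta=\dist(\mathcal R_0,S)>0$. Let $V$ be a linear subspace of maximal dimension contained in $\cR_\infty=\bigcap_k\cR_k$. Let $\pi$ be the orthogonal projection onto $V^\perp$ and put $a_k=\|\pi A_k\|$. Then $a_{k+1}\le Ma_k$.

\emph{Case 1: $a_{k+1}=0$ for some $k\ge0$.} Then $V$ contains $K_{k+1}$ and does not meet $S$. So the second condition in \eqref{eq:move} holds for all $w\in V$ and all $r>0$. By \eqref{eq:closure}, the subspace $V+A_kE_k$ lies in $\cR_k$. This subspace contains $K_k$ and does not meet $S$, so the argument can be repeated at step $k-1$, and so on. We end with $E=A_0E_0\subset\cR_0$, which is impossible because $S\neq\emptyset$.

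\emph{Case 2: $a_k>0$ for all $k$.} Choose unit vectors $u_k\in E_k$ with $|\pi A_ku_k|=a_k$. Along a subsequence, the vectors $e_k=\pi A_ku_k/a_k$ converge to a unit vector $e\in V^\perp$.

Suppose that $V+te\subset\cR_\infty$ for some $t\in\R$, and put $r=\delta/(2Ma_k)$. For $w\in V+te$, the set $w+rK_{k+1}$ is within distance $ra_{k+1}\le\delta/2$ of $V+te$, so it does not meet $S$. We apply \eqref{eq:closure} with $\theta=\tau u_k/a_k$ and obtain
\[
V+te+\tau e_k\subset\cR_k\qquad\text{whenever }|\tau|\le\frac{\eps\delta}{2M}.
\]
The sets $\cR_k$ are closed and decreasing. Letting $k\to\infty$ along the subsequence, we get $V+(t+\tau)e\subset\cR_\infty$ for the same values of $\tau$. Starting from $t=0$ and iterating, we find $V+\R e\subset\cR_\infty$. This contradicts the maximality of $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:endo}]
Fix a Riemannian metric on $\M$, with distance $d$, and let $M\ge1$ bound $\|Df\|$. It suffices to find maps $C^1$-close to $f$ with periodic points close to $x$. Conjugation by a diffeomorphism $C^1$-close to the identity then makes $x$ itself periodic. We may thus assume that $x$ is not a limit of periodic points of $f$.

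\emph{Step 1: selection of the later return.} For each large integer $p$ take an orbit segment $x_0,\dots,x_m$ with both endpoints within $p^{-2}$ of $x$. We omit $p$ from the notation. The points of the segment are distinct, since otherwise $x_m$ would be periodic. Among the pairs $a<b$ with $d(x_b,x)<1/p$, choose one, $(i_0,j)$, that minimizes
\[
\frac{d(x_a,x_b)}{1/p-d(x_b,x)} ,
\]
and put $s=d(x_{i_0},x_j)$. The minimum is at most $2/(p-1)$. By minimality, for each fixed $R$, any two points of the segment that lie within $Rs$ of $x_j$ are at distance at least $(1-o(1))s$ from each other as $p\to\infty$.

Both $x_{i_0}$ and $x_j$ tend to $x$, which is not periodic, so $j\to\infty$. After passing to a subsequence, $x_{j-k}\to b_k$ for every $k\ge0$. Then $b_0=x$ and $f(b_{k+1})=b_k$. The points $b_k$ are distinct, since otherwise $x$ would be periodic. We identify a neighborhood of $b_k$ with a ball in $E_k=T_{b_k}\M$ by the exponential map, we do the same at $f(x)$, and we put $L_k=Df(b_k)$.

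Let $S_p\subset E_0$ be the set of the points $(x_a-x_j)/s$, where $a<j$ and $x_a$ lies in the chart at $x$. By the separation just proved, each ball of $E_0$ contains a bounded number of points of $S_p$ for large $p$. Passing to a further subsequence, we obtain a set $S$ with two properties: every point of $S$ is a limit of points of $S_p$, and every accumulation point of a sequence $z_p\in S_p$ belongs to $S$. Distinct points of $S\cup\{0\}$ are at distance at least $1$, and $0\notin S$. The points $x_{i_0}$ show that $S$ is not empty.

\emph{Step 2: the pseudo orbit.} Fix $\eps\in(0,1/8)$. By Lemma \ref{lem:game} there are admissible moves
\[
w_N=0,\qquad w_k=w_{k+1}+A_k\theta_k\quad(k=N-1,\dots,0),
\]
with radii $r_k$ in \eqref{eq:move}, and a point $z\in S$, such that $|w_0-z|<\eps/M$. These data do not depend on $p$. Choose $i<j$ with $(x_i-x_j)/s\to z$. Then $j-i\to\infty$. Define
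\[
d_N=0,\qquad d_k=L_{k+1}d_{k+1}+\theta_k,\qquad y_k=x_{j-k}+sd_k .
\]
Then $A_kd_k=w_k$ and $y_N=x_{j-N}$, and $|y_0-x_i|<\eps s/M$ for large $p$. Consider the cyclic list
\[
\Gamma=(x_{i+1},\dots,x_{j-N-1},y_N,y_{N-1},\dots,y_0).
\]
For large $p$, its only nonzero jumps are
\begin{equation}\label{eq:jumps}
|y_k-f(y_{k+1})|=|s\theta_k+o(s)|\le2\eps r_ks\quad(0\le k<N),\qquad|x_{i+1}-f(y_0)|\le2\eps s .
\end{equation}

\emph{Step 3: separation.} We claim that, for large $p$, no other entry of $\Gamma$ is within $r_ks$ of $y_{k+1}$, and no other entry is within $s/2$ of $y_0$. The points $y_k$ tend to the distinct points $b_k$, so only the entries $x_l$ with $i<l<j-N$ have to be considered.

Suppose that $x_l=y_{k+1}+su$ with $|u|\le r_k$, for infinitely many $p$. Applying $f^{k+1}$, we get
\[
(x_{l+k+1}-x_j)/s=w_{k+1}+A_{k+1}u+o(1).
\]
The left-hand side belongs to $S_p$, because $l+k+1<j$. In the limit we obtain a point of $S$ in $w_{k+1}+r_kK_{k+1}$, which contradicts \eqref{eq:move}. Next, if $|x_l-y_0|\le s/2$, then $|x_l-x_i|\le5s/8$, which contradicts the separation in Step 1. The claim is proved.

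Fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ near $0$ and vanishes on $[1,\infty)$. Let $y$ be one of the points $y_N,\dots,y_0$, let $e$ be the jump at $y$, and let $\varrho$ be the corresponding radius, $r_ks$ or $s/2$. We add $\chi(|u-y|/\varrho)\,e$ to the expression of $f(u)$ in the charts. These $N+1$ modifications have disjoint supports, and each one affects only one point of $\Gamma$. So $\Gamma$ is a periodic orbit of the resulting map $g$. By \eqref{eq:jumps}, $|e|/\varrho\le4\eps$. Hence the $C^1$ distance from $g$ to $f$ is at most $C\eps+o(1)$, with $C$ independent of $\eps$. Since $y_0\to x$ and $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Applications}\label{sec:appl}

The first application concerns the condition on the non-wandering set in the definition of Morse--Smale systems. It shows that this condition can be tested on periodic orbits alone.

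\begin{corollary}
Assume (H1) and $\kappa=0$. Then either every non-wandering point of $f$ is periodic, or there are arbitrarily $C^1$-small finite rank perturbations of $f$ having periodic orbits of arbitrarily large minimal period.
\end{corollary}

\begin{proof}
Let $x\in\Omega(f)$ be non-periodic. Theorem \ref{thm:main} gives perturbations $h_j\to0$ and periodic points $y_j\to x$ of $f+h_j$. If their periods had a bounded subsequence, $x$ would be periodic.
\end{proof}

We now extend to infinite dimension the general density theorem of Pugh \cite{Pugh2} and the approximation of ergodic measures that follows from \cite{Mane2}. Let $X$ be a separable infinite dimensional Banach space and let $\U$ be an open ball. Let $\K$ be the set of $C^1$ maps $f:\U\to\U$ with bounded derivative such that $\overline{f(\U)}$ is a compact subset of $\U$. With the norm $\sup|f|+\sup\|Df\|$, this is an open subset of a Banach space, and so a Baire space. Every $f\in\K$ has the attractor $\A_f=\bigcap_nf^n(\overline{f(\U)})$, and $\kappa=0$. A periodic point $y$ of period $n$ is \textbf{hyperbolic} if $Df^n(y)$ has no spectrum on the unit circle.

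\begin{theorem}\label{thm:generic}
For $f$ in a residual subset of $\K$:
\begin{enumerate}
\item $f|_{\A_f}$ is injective;
\item $\Omega(f)$ is the closure of the set of hyperbolic periodic points;
\item every ergodic invariant probability measure is a weak limit of invariant probability measures carried by hyperbolic periodic orbits.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $\K_n$ be the set of $f\in\K$ such that $f(u)\neq f(u')$ whenever $u,u'\in\A_f$ and $|u-u'|\ge1/n$. If $g\to f$ in $\K$, then $g^m\to f^m$ uniformly for each $m$, and $\A_g\subset g^m(\U)$. So $\A_g$ eventually lies in any given neighborhood of $\A_f$. Together with the compactness of $\A_f$, this shows that $\K_n$ is open.

To prove that $\K_n$ is dense, fix $f\in\K$. By compactness there are $\ell_1,\dots,\ell_m\in X^*$ and a neighborhood $V$ of $\A_f$ such that any $u,u'\in V$ with $|u-u'|\ge1/n$ are separated by some $\ell_i$. The set $Q=\overline{f(\U)}-\overline{f(\U)}$ is compact. Since $X$ is not $\sigma$-compact, we can choose successively
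\[
e_i\notin\operatorname{span}\{e_1,\dots,e_{i-1}\}+\R Q,\qquad 1\le i\le m .
\]
Then $\sum c_ie_i\in Q$ only if all $c_i$ vanish. For small $t>0$, the map $g=f+t\sum\ell_i(\cdot)e_i$ belongs to $\K$, and $\A_g\subset V$. If $g(u)=g(u')$, then $t\sum\ell_i(u-u')e_i\in Q$, so $\ell_i(u)=\ell_i(u')$ for all $i$. Hence $g\in\K_n$. Item (1) holds on $\bigcap_n\K_n$.

(2) and (3). We first observe that a periodic orbit of $g\in\K$ can be made hyperbolic without moving it. Let $y$ have minimal period $n$, and let $\Pi$ be the real spectral projection of the compact operator $Dg^n(y)$ associated with the unit circle. It has finite rank. Let $\varphi$ be a smooth bounded function with bounded derivative that equals $1$ near $y$ and $0$ near the other points of the orbit, constructed as in the proof of Lemma \ref{lem:realize}. For small $t>0$, the map
\[
u\mapsto g(u)+t\varphi(u)Dg(y)\Pi(u-y)
\]
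belongs to $\K$ and has the same periodic orbit. The derivative of its $n$-th iterate at $y$ is $Dg^n(y)(I+t\Pi)$, which has no spectrum on the unit circle.

Let $(V_k)$ be a countable base of $X$, and let $(W_k)$ be a countable base of the space of Borel probability measures on $X$ with the weak topology. Let $H_k$ be the set of maps in $\K$ with a hyperbolic periodic point in $V_k$. Let $H_k'$ be the set of maps in $\K$ with a hyperbolic periodic orbit whose measure lies in $W_k$. These sets are open by the implicit function theorem, so their boundaries are nowhere dense. Let $f\in\bigcap_n\K_n$ lie outside all these boundaries.

If $V_k$ meets $\Omega(f)$, then item (1) of Theorem \ref{thm:main} and the observation above give $f\in\overline{H_k}$. Hence $f\in H_k$. Since $\Omega(f)$ is closed and contains the periodic points, this proves (2).

Let $\mu\in W_k$ be ergodic. If $\mu$ is carried by a periodic orbit, the observation gives $f\in\overline{H'_k}$. Otherwise choose a non-periodic point $x$ whose empirical measures converge to $\mu$ and for which item (2) of Theorem \ref{thm:main} holds. As $\eta\to0$, the periods $n$ in that statement tend to infinity, and the measures on the shadowing periodic orbits converge to $\mu$. Again $f\in\overline{H_k'}$. In both cases $f\in H_k'$, which proves (3).
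\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:cover}]
(1) Fix $\delta'$ with $\max_{\mathcal F}\beta<\delta'<\delta$. Cover $\mathcal F$ by finitely many balls of radius $\delta-\delta'$ centered in $\mathcal F$, and cover the image of $B_X$ under each center by finitely many balls of radius $\delta'$. This gives $\nu$ such that each $L\in\mathcal F$ maps $B_X$ into a union of $\nu$ balls of radius $\delta$. By linearity, $L$ maps any ball of radius $r$ into $\nu$ balls of radius $\delta r$, and (1) follows by induction.

(2) Take $\kappa<\delta'<\delta<1$, and let $\nu$ be given by (1) for $\delta'$ and $\mathcal F=\{Df(x):x\in\A\}$. By compactness there is $r_0>0$ such that $u\in\U$ and $\|Df(u)-Df(x)\|\le\delta-\delta'$ whenever $x\in\A$ and $|u-x|\le2r_0$. Consider a ball with center $c$ and radius $r\le r_0$ that contains a point $x\in\A$. Its image under $f$ lies within $(\delta-\delta')r$ of $f(c)+rDf(x)B_X$, so it is covered by $\nu$ balls of radius $\delta r$. We start from a cover of $\A$ by $\nu_0$ balls of radius $r_0$ and iterate, discarding at each step the balls that miss $\A$. Since $f(\A)=\A$, we obtain a cover of $\A$ by $\nu_0\nu^m$ balls of radius $\delta^mr_0$, for every $m$.
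\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:realize}]
Let $e_j$ be the jump at $z_j$, and put $d_j=\min_{i\neq j}|z_i-z_j|$. By the Hahn--Banach theorem there are $\ell_1,\dots,\ell_m\in X^*$ of norm one such that $\max_a|\ell_a(z_i-z_j)|=|z_i-z_j|$ for all $i,j$. For a large integer $q$, the seminorm
\[
P(u)=\Big(\frac1m\sum_{a=1}^m\ell_a(u)^{2q}\Big)^{1/(2q)}
\]
satisfies $P(u)\le|u|$ and $P(z_i-z_j)\ge0.9\,|z_i-z_j|$. It is smooth outside its kernel, and there $\|DP\|\le1$. Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ on $[1,\infty)$, with $|\chi'|\le1.2$. Define
\[
h(u)=\sum_{j=1}^n\chi\Big(\frac{P(u-z_j)}{0.45\,d_j}\Big)e_j .
\]
The sets $\{u:P(u-z_j)<0.45\,d_j\}$ are pairwise disjoint, because
\[
0.45\,(d_i+d_j)\le0.9\,|z_i-z_j|\le P(z_i-z_j),\qquad i\ne j .
\]
Hence $h(z_j)=e_j$, $|h|\le\max_j|e_j|$ and $\|Dh\|\le1.2\,\theta/0.45\le3\theta$.
\end{proof}

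\end{document}
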